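\documentclass[12pt]{amsart}
\usepackage{amssymb}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Hyp{\mathbb H}
\def\Sph{\mathbb S}
\def\cS{\mathcal S}
\newtheorem{lem}{Lemma}
\title{Kleinian groups with three invariant components}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
A Kleinian group in the Riemann sphere has at most two invariant
components. We show that this fails in the $3$-sphere even for
finitely generated groups. We construct a geometrically finite
group whose ordinary set consists of exactly three components,
all of them invariant. Its limit set is the common boundary of
these three domains.
\end{abstract}
\maketitle

\section{Introduction and main result}

By a Kleinian group in $\Sph^n$ we mean a discrete group $G$ of
M\"obius transformations of $\Sph^n$ whose limit set $\Lambda$ is
infinite and whose ordinary set $\Omega=\Sph^n\setminus\Lambda$ is
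not empty. It also acts on the hyperbolic space $\Hyp^{n+1}$.
A finitely generated Kleinian group is {\em geometrically finite} if
the $1$-neighborhood of the convex hull of $\Lambda$ has finite
volume modulo $G$; see \cite{Bow} for equivalent definitions.
General references for $n\geq 3$ are \cite{Kap,KAG}.

A component of $\Omega$ is called {\em invariant} if every element of
$G$ maps it onto itself. For $n=2$, Accola \cite{Acc} proved that
there are at most two invariant components. Maskit \cite{Mas} proved
that a finitely generated group with two of them is quasi-Fuchsian,
so that $\Lambda$ is a Jordan curve.

The corresponding objects in iteration theory are the completely
invariant Fatou components. A meromorphic function with finitely many
singular values has at most two \cite{BKL}. Bergweiler and Eremenko
\cite{BE} showed that if it has two, then its Julia set, including
$\infty$, is a Jordan curve. They choose a core in each of the two
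domains and observe that invariance makes the full preimage of the
core connected. In the plane, two such preimages leave only a strip
between them. Without a finiteness assumption there is more room:
Rempe-Gillen and Sixsmith \cite{RS} found functions for which
infinitely many disjoint domains have connected preimages.

The situation for groups in $\Sph^3$ has been similar. The limit set
of a geometrically finite group with two invariant components can be
wildly embedded \cite{AT}, and Tetenov \cite{Tet} constructed
infinitely generated groups with more than two invariant components.
As far as we know, it has remained open whether a finitely generated
group, in any dimension, can have more than two. We answer this
question in the lowest dimension in which it arises.

\medskip

\noindent
{\bf Theorem.} {\em
There exists a finitely generated, torsion-free Kleinian group $G$
in $\Sph^3$ such that
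\begin{itemize}
\item[$(i)$] $G$ is geometrically finite,
\item[$(ii)$] $\Omega$ has exactly three components, and each of
them is invariant,
\item[$(iii)$] $\Lambda$ is the boundary of each of these components,
\item[$(iv)$] the conformal boundary $\Omega/G$ of the manifold
$\Hyp^4/G$ has three components, and the fundamental group of each
of them maps onto $G$.
\end{itemize}
}

\medskip

By (iii), the components are Lakes of Wada; see \cite{PW} for such
sets in higher dimensions. Our group contains parabolic elements.
We do not decide whether convex cocompact examples exist, nor whether
the number of invariant components can be arbitrarily large.

In loose analogy with the connected preimages in \cite{BE},
we choose three cores so that their full orbits are connected and
disjoint, and obtain the invariant components from these orbits.
The cores come from a coloring of the unit cubes of $\R^3$ in which
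three connected color classes are woven through each other. The
balls inscribed in two adjacent cubes only touch, and to join them we
have to add a further ball. There is no room to do this for all
pairs at once. We therefore let the coloring vary from one chamber of
a reflection group to the next, and join different pairs in different
chambers. The colorings are given in \S\ref{examples}.

The use of convex unions of right-angled chambers goes back to Scott
\cite{Sco}. Colorings which have to match across walls occur in the
work of Agol \cite{Agol}, and states which change when a wall is
crossed occur in the work of Jankiewicz, Norin and Wise \cite{JNW}.

\section{Proof of the Theorem}

Tile $\R^3$ by the unit cubes centered at the points of $\Z^3$, and
denote each cube by its center. The eight cubes around a vertex of
the tiling form a {\em block}. We write $[i,j,k]$ both for the vertex
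$(i+\frac12,j+\frac12,k+\frac12)$ and for its block
$\{i,i+1\}\times\{j,j+1\}\times\{k,k+1\}$, and call them {\em even} or
{\em odd} according to the parity of $i+j+k$.
A {\em link} is a pair of cubes with a common face. Two opposite
corners of this face are even. So a link lies in exactly two even
blocks, and these blocks have no other cubes in common.

For a cube $y$ let $B_y$ be the inscribed open ball, of radius $1/2$.
For a vertex $v$ let $B_v$ be the open ball of radius $1/\sqrt2$
about $v$. Two of these balls are orthogonal if they belong to a cube
and one of its corners, or to the two ends of an edge. In all other
cases they are disjoint.

The balls cover all of $\R^3$ except the centers of the faces.
Indeed, for $x\in[0,\frac12]^3$ and $v=(\frac12,\frac12,\frac12)$ we have
$$\left(|x|^2-\tfrac14\right)+\left(|x-v|^2-\tfrac12\right)
=\sum_{m=1}^3 x_m(2x_m-1)\leq 0,$$
and both brackets vanish only at the centers of faces.

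Let $P$ be the closed part of the upper half-space $\Hyp^4$ which lies
outside the hemispheres over these balls. This is a right-angled
polyhedron. Its only ideal points are $\infty$ and the centers of the
faces. It has a facet $F_f$ for each cube or vertex $f$, and we denote
the reflection in $F_f$ by $r_f$. Let $W$ be the group generated by
the $r_f$. The images of $P$ under $W$ are called {\em chambers}, and
the hyperplanes containing their facets are called {\em walls}.
We use the following standard facts \cite{Dav,Vin}.

\begin{lem}\label{cox}
The group $W$ is discrete, $P$ is a fundamental polyhedron, and the
walls form a locally finite family. Defining relations for $W$ are
$r_f^2=1$, and $r_fr_h=r_hr_f$ for orthogonal $B_f$ and $B_h$. Moreover:
\begin{itemize}
\item[$(a)$] If $g,g'\in W$ and the facets $g(F_f)$ and $g'(F_{f'})$
lie in the same wall, then $f=f'$, and $g^{-1}g'$ belongs to the group
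generated by $r_f$ and the $r_h$ with $B_h$ orthogonal to $B_f$.
\item[$(b)$] Let $M$ be a convex union of chambers. If two walls which
contain facets of $M$ intersect, then some chamber in $M$ has facets
in both of them.
\end{itemize}
\end{lem}

Here (a) is the description of the centralizer of a generator in a
right-angled Coxeter group. Part (b) is Andreev's theorem that two
facets of an acute-angled polyhedron meet if their hyperplanes do.

A {\em coloring} is a map from the set of cubes to $\Z/3$. Let $\cS$
be a set of colorings, let $\varphi\in\cS$, and consider a link with
even blocks $z$ and $z'$. We say that the link is {\em openable} in
$\varphi$ if there are $\varphi=\varphi_0,\varphi_1,\dots,\varphi_m$ in
$\cS$, with $m\geq0$, such that consecutive colorings agree on $z$ or
on $z'$, and one of the blocks $z,z'$ is monochromatic in $\varphi_m$.
The two cubes of an openable link have the same color, since they lie
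in both blocks.

\begin{lem}\label{col}
There are an even integer $N\geq4$ and a nonempty finite set $\cS$ of
$N\Z^3$-periodic colorings such that for every $\varphi\in\cS$:
\begin{itemize}
\item[$(a)$] each block either contains all three colors, or is even
and monochromatic,
\item[$(b)$] any two cubes of the same color are joined by a chain of
openable links.
\end{itemize}
\end{lem}

This is proved in \S\ref{examples}. The next lemma will let us open
all links with a group that is still finitely generated.

\begin{lem}\label{close}
Let $\cS$ and $Z$ be finite sets, with $\cS\neq\emptyset$ and
$|Z|\geq2$. For each $z\in Z$ let $\sim_z$ be an equivalence relation
on $\cS$. Then there are a nonempty finite set $U$, a map
$\pi\colon U\to\cS$ and involutions $\sigma_z$ of $U$ such that for
all $u\in U$:
\begin{itemize}
\item[$(a)$] $\pi(\sigma_zu)\sim_z\pi(u)$ for $z\in Z$,
\item[$(b)$] for $z\neq z'$ the sequence
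$\pi(u),\pi(\sigma_zu),\pi(\sigma_{z'}\sigma_zu),
\pi(\sigma_z\sigma_{z'}\sigma_zu),\dots$
contains the whole class of $\pi(u)$ for the equivalence relation
generated by $\sim_z$ and $\sim_{z'}$.
\end{itemize}
\end{lem}

{\em Proof}.
Let $H_z$ be the group of all permutations of $\cS$ which preserve
each class of $\sim_z$. The orbits of $H_{z,z'}=\langle H_z,H_{z'}\rangle$
are the classes occurring in (b).

Let $n$ be a large even integer. Let $D$ be a product of dihedral
groups of order $2n$, with one factor for each pair $\{z,z'\}\subset Z$.
Name the two standard generators of this factor after $z$ and $z'$.
Let $\tau_z\in D$ be the involution whose coordinate is the generator
named $z$ in each factor that has one, and the identity in the other
factors. Then $\tau_z\tau_{z'}$ has order $n$. So in the graph with
edges $\{d,d\tau_z\}$, each coset $d\langle\tau_z,\tau_{z'}\rangle$ is
a cycle of length $2n$. The number of these cycles is bounded by a
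polynomial in $n$.

Choose $\alpha(d,z)\in H_z$ uniformly at random, subject to
$\alpha(d\tau_z,z)=\alpha(d,z)^{-1}$, and independently for different
edges. Fix a base point on each cycle. The partial products of the
$\alpha$ along a cycle form a random walk on $H_{z,z'}$ whose steps
are alternately uniform in $H_z$ and in $H_{z'}$. There are an even
number $\ell$ and $p>0$, independent of $n$, such that from any
position the walk visits all of $H_{z,z'}$ within $\ell$ steps with
probability at least $p$. So the probability that it misses an element
is at most $(1-p)^{\lfloor 2n/\ell\rfloor}$. For large $n$ we can
therefore choose $\alpha$ so that no element is missed on any cycle.

Put $U=\cS\times D$, $\pi(\varphi,d)=\varphi$ and
$$\sigma_z(\varphi,d)=(\alpha(d,z)\varphi,\,d\tau_z).$$
These maps are involutions satisfying (a). The orbit of $u$ under
$\langle\sigma_z,\sigma_{z'}\rangle$ contains a point
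$(\varphi_0,d_0)$, where $d_0$ is the base point of a cycle. Hence its
image under $\pi$ contains $H_{z,z'}\varphi_0$, which is the class of
$\pi(u)$. As $U$ is finite, the alternating sequence in (b) runs
through the whole orbit.~\hfill$\Box$

\medskip

{\em Proof of the Theorem}.
Take $N$ and $\cS$ from Lemma~\ref{col}, and let $T$ be the group of
translations by $N\Z^3$. It preserves $P$ and normalizes $W$, so
$\Gamma=W\rtimes T$ is discrete. We apply Lemma~\ref{close} with $Z$
the set of even vertices modulo $T$, where $\varphi\sim_z\varphi'$
means that $\varphi$ and $\varphi'$ agree on the block $z$.

\medskip

\noindent
{\bf 1}. We first color the chambers and some of the walls.
Let $r_z$ act on $U$ as $\sigma_z$ if $z$ is an even vertex. Let the
other reflections $r_f$, and the group $T$, act trivially. Two even
vertices never have orthogonal balls, so by Lemma~\ref{cox} this
defines a right action of $\Gamma$ on $U$. Fix $u_0\in U$. To the
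chamber $gP$, where $g\in W$, we attach the {\em label} $u_0g$ and
the coloring $\varphi_g=\pi(u_0g)$.

We call a wall {\em closed} in the following two cases:
\begin{itemize}
\item[--] it contains a facet $g(F_y)$, where $y$ is a cube; we then
give it the color $\varphi_g(y)$;
\item[--] it contains a facet $g(F_z)$, where the block $z$ is
monochromatic in $\varphi_g$; we then give it the color of this block.
\end{itemize}

By Lemma~\ref{cox}(a), neither the conditions nor the colors depend
on the choice of $g$. Indeed, the balls orthogonal to $B_y$ belong to
the corners of $y$, and by Lemma~\ref{close}(a) the corresponding
reflections do not change the color of $y$. If $z$ is even, the balls
orthogonal to $B_z$ belong to cubes and to odd vertices. Their
reflections act trivially, and $r_z$ does not change the coloring
on~$z$. Odd blocks are never monochromatic.

Let $M$ be the closure of that component of the complement of the
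closed walls which contains the interior of $P$. This is a convex
union of chambers. Put
$$G=\{\gamma\in\Gamma: u_0\gamma=u_0,\ \gamma M=M\}.$$
An element $\gamma\in\Gamma$ fixing $u_0$ preserves the labels of the
chambers. Since the colorings are $T$-periodic, it also preserves the
family of closed walls and their colors. So it belongs to $G$ as soon
as it maps one chamber of $M$ to a chamber of $M$. It follows that
chambers of $M$ with the same label are equivalent under $G$, and that
\begin{equation}\label{par}
gTg^{-1}\subset G\quad\text{whenever }gP\subset M.
\end{equation}

Thus $G$ acts on the connected adjacency graph of the chambers of $M$
with finitely many orbits of vertices and edges, and with vertex
stabilizers isomorphic to $\Z^3$. Hence $G$ is finitely generated.

The part of $P$ above a fundamental cube for $T$ is the convex hull of
finitely many ordinary and ideal points. So its $1$-neighborhood has
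finite volume. Finitely many copies of this part cover $M$ modulo $G$,
and the closed convex invariant set $M$ contains the convex hull of
the limit set $\Lambda$ of $G$. This gives the finite volume condition
in (i).

\medskip

\noindent
{\bf 2}. Next we define three disjoint invariant open sets.
Each wall containing a facet of $M$ cuts off an open ball in $\Sph^3$
on the side away from $M$. We call these the {\em outer balls} and
give them the colors of their walls. They are the balls $gB_f$, where
$gP\subset M$ and $f$ is either a cube or a vertex whose block is
monochromatic in $\varphi_g$. We say that $gB_f$ {\em belongs} to the
chamber $gP$. For $a\in\Z/3$ let $\Omega_a$ be the union of the outer
balls of color $a$.

Each $\Omega_a$ is open and $G$-invariant. It does not meet $\Lambda$,
since the orbit of a point of $M$ stays in $M$.

Suppose that two different outer balls intersect. Then their walls
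intersect, for otherwise $M$ would lie between the walls and the balls
would be disjoint. By Lemma~\ref{cox}(b) the two balls belong to one
chamber $gP$, so they are $gB_f$ and $gB_h$ with $B_f$ and $B_h$
orthogonal. Neither two cubes nor two even vertices have orthogonal
balls. Hence one of $f,h$ is a monochromatic block and the other is a
cube in it, and the two balls have the same color. Thus $\Omega_0$,
$\Omega_1$ and $\Omega_2$ are disjoint.

\medskip

\noindent
{\bf 3}. We claim that each $\Omega_a$ is connected.
Let $gP\subset M$, and let $\{y,y'\}$ be a link of color $a$ which is
openable in $\varphi_g$. Let $z$ and $z'$ be its even blocks; they are
distinct modulo $T$. Consider the sequence
$$g_0=g,\quad g_1=gr_z,\quad g_2=gr_zr_{z'},\quad
g_3=gr_zr_{z'}r_z,\quad\dots$$
By Lemma~\ref{close}(b) there is a first $m$ such that one of the two
blocks, call it $z^*$, is monochromatic in $\varphi_{g_m}$. No closed
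wall is crossed before this moment, so $g_mP\subset M$, and
$g_mB_{z^*}$ is an outer ball. Since $r_z$ and $r_{z'}$ preserve both
$B_y$ and $B_{y'}$, we have
$$g_mB_y=gB_y\quad\text{and}\quad g_mB_{y'}=gB_{y'}.$$
The outer ball $g_mB_{z^*}$ meets both of these balls. So $gB_y$ and
$gB_{y'}$ lie in the same component of $\Omega_a$.

The ball of a monochromatic block meets the balls of its cubes.
Lemma~\ref{col}(b) now shows that all outer balls of color $a$ which
belong to $gP$ lie in one component of $\Omega_a$.

Let $gP$ and $gr_vP$ be adjacent chambers of $M$. The wall between them
is not closed, so by Lemma~\ref{col}(a) the block $v$ contains a cube
$y$ with $\varphi_g(y)=a$. The ball $gB_y=gr_vB_y$ belongs to both
chambers. Hence the component of $\Omega_a$ just found is the same for
adjacent chambers, and therefore for all chambers of $M$. This proves
the claim.

\medskip

\noindent
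{\bf 4}. We show that
$E=\Omega\setminus(\Omega_0\cup\Omega_1\cup\Omega_2)$ is at most countable.
Let $\xi\in\Sph^3$ lie in no outer ball. Then the geodesic ray from an
interior point of $P$ to $\xi$ stays in $M$. If it meets only finitely
many walls, then $\xi$ is an ideal point of a chamber, and there are
only countably many such points.

Otherwise the ray crosses infinitely many walls. By local finiteness,
the closed balls in $\Sph^3$ on the far sides of these walls have
diameters tending to $0$, and all of them contain $\xi$. Beyond each of
the walls there is a chamber $gP\subset M$. The point $g(\infty)$ lies
in the corresponding closed ball, and it is a limit point by
(\ref{par}). Hence $\xi\in\Lambda$, so $\xi\notin E$.

\medskip

\noindent
{\bf 5}. A countable set does not separate a domain in $\Sph^3$.
So if $D$ is a component of $\Omega$, then $D\setminus E$ is connected,
and by Step~2 it lies in a single $\Omega_a$. By Step~3, each
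$\Omega_a$ lies in a single component $D_a$ of $\Omega$. Thus the
components of $\Omega$ are precisely $D_0$, $D_1$ and $D_2$, and they
are distinct. They are invariant because the $\Omega_a$ are. This
proves (ii). The orbit of a point of $D_a$ accumulates at every point
of $\Lambda$, and (iii) follows.

By Selberg's lemma, $G$ has a torsion-free, orientation-preserving
subgroup of finite index. This subgroup is finitely generated, has the
same limit set, and still satisfies (i)--(iii). We replace $G$ by it.
Then $D_a\to D_a/G$ is a connected regular covering with group $G$,
which gives (iv).~\hfill$\Box$

\section{Examples}
\label{examples}

We give three explicit colorings and then combine them to prove
Lemma~\ref{col}. We need six {\em types} of a link in a block. In
their description $a,b,c$ are the three colors, in any order.

Call a block {\em standard} if two opposite sides of it are each
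divided into two monochromatic links, in different directions, with
colors $a,b$ on one side and $a,c$ on the other. In a standard block,
\begin{itemize}
\item[--] the link of color $a$ joining the two sides has type 1,
\item[--] the other two links of color $a$ have type 2,
\item[--] the links of colors $b$ and $c$ have type 3.
\end{itemize}

Now let $x_1,x_2,x_3,x_4$ be the cubes on one side of a block, in
cyclic order, and let $x_1',x_2',x_3',x_4'$ be their neighbors on the
opposite side. Suppose that $x_1,\dots,x_4$ have the colors
$(a,a,a,c)$. We say that the link $\{x_1,x_2\}$ has type 4, 5 or 6 if
$x_1',\dots,x_4'$ have the colors
$$(b,b,c,c),\qquad (b,c,c,c)\qquad\text{or}\qquad (b,b,b,c),$$
respectively.

In all six cases, the type determines the colored block together with
the link, up to an isometry and a permutation of the colors.

\medskip

\noindent
{\bf Example 1.}
Give the cube $(i,j,k)$ the color $k+\varepsilon\pmod 3$, where
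$\varepsilon\in\{0,1\}$ is determined by
$$\varepsilon\equiv j+\lfloor k/2\rfloor\ \ (k\text{ even}),\qquad
\varepsilon\equiv i+\lfloor k/2\rfloor\ \ (k\text{ odd})\pmod 2.$$
We call this coloring the {\em woodpile}. Layer $k$ consists of
parallel monochromatic {\em rods} with the alternating colors $k$ and
$k+1$. The layers which we shall need are as follows.
$$\begin{array}{c|c|c|c|c|c}
k&-1&0&1&2&3\\ \hline
\text{color depends on}&i&j&i&j&i\\
\text{this coordinate even}&0&0&1&0&1\\
\text{this coordinate odd}&2&1&2&2&0
\end{array}$$
All blocks are standard. A link in a rod has type 2 in one of its even
blocks and type 3 in the other.

\medskip
{\em Verification.}
The rods of consecutive layers $k$ and $k+1$ are perpendicular, and
these layers have only the color $k+1$ in common. So the blocks are
standard. One even block of a link in a rod reaches into the layer
above, and the other into the layer below. The color of the rod occurs
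in exactly one of these two layers.

\medskip

\noindent
{\bf Remark.}
The rods of color $k+1$ in the layers $k$ and $k+1$ cross each other
and form a connected square grid, which we call a {\em net}. Every
cube lies in exactly one net. The color $k+2$ is absent from layer
$k$. It occurs in the layers $k-1$ and $k+1$, on rods which lie
exactly above each other.

\medskip

\noindent
{\bf Example 2.}
Take a cube in layer $k$ of the woodpile which lies between two rods
of color $k+2$, and give it this color. We call it a {\em pillar}. It
joins two consecutive nets of its color by two vertical links. These
links have type 5 or 6 in every block that contains them and contains
no other recolored cube.

We also use two {\em double pillars}. For the first, give $(0,0,2)$
the color $1$ and $(1,0,1)$ the color $0$. Then the link
$\{(0,0,2),(0,0,1)\}$ has the types 5 and 4 in its two even blocks.
For the second, give $(0,1,2)$ the color $1$ and $(1,2,1)$ the color
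$0$. Then the link $\{(0,1,2),(0,1,1)\}$ has the types 6 and 4.
In all these colorings, every block contains all three colors.

\medskip
{\em Verification.}
A block can lose a color only if both cubes which it has in some rod
are recolored. This does not happen here.

For a vertical link of a pillar, let $x_1$ be the pillar and let
$x_2,x_3$ lie in the adjacent rod of its color. Then $x_2',x_3'$ lie
in a parallel rod, whose color also occurs in the layer of the pillar.
In that layer, $x_4,x_4'$ lie in one rod and $x_1'$ lies in the other.
The type is 5 if $x_2'$ has the color of $x_4$, and it is 6 if $x_2'$
has the color of $x_1'$.

For the double pillars we read off the following colors, where $x_1$
and $x_2$ are the cubes of the link in the order given above.
$$\begin{array}{c|c|c|c|c|c}
&\text{block}&x_3&x_1,\dots,x_4&x_1',\dots,x_4'&\text{type}\\ \hline
\text{first}&[-1,0,1]&(0,1,1)&1,1,1,2&0,2,2,2&5\\
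&[0,-1,1]&(0,-1,1)&1,1,1,2&0,0,2,2&4\\ \hline
\text{second}&[-1,0,1]&(0,0,1)&1,1,1,0&2,2,2,0&6\\
&[0,1,1]&(0,2,1)&1,1,1,0&2,2,0,0&4
\end{array}$$

\medskip

\noindent
{\bf Example 3.}
In the woodpile, give the cubes
$$(0,0,0),\quad(1,0,0),\quad(1,0,1),\quad(1,1,1)$$
the color $1$. Give $(1,-1,0)$ the color $0$ and $(2,0,1)$ the color
$2$. Then the even block $[0,0,0]$ is monochromatic, and all other
blocks contain all three colors. The block $[0,0,0]$ contains links
whose types in their other even blocks are 1, 3 and 4. Each of the
cubes $(1,-1,0)$ and $(2,0,1)$ is joined to an unchanged cube by a
link which has type 4 in an even block.

\medskip
{\em Verification.}
The map $(i,j,k)\mapsto(1-j,1-i,1-k)$, combined with the exchange of
the colors $0$ and $2$, preserves the woodpile, the new coloring and
the parity of blocks. Up to this symmetry, the only adjacent cubes of
a rod which are both recolored are $(0,0,0)$ and $(1,0,0)$. So apart
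from $[0,0,0]$, we need only check that the blocks $[0,0,-1]$,
$[0,-1,-1]$ and $[0,-1,0]$ still contain the color $0$. The first two
contain it in layer $-1$, and the third contains $(1,-1,0)$.

The even blocks $[-1,1,0]$ and $[0,1,-1]$ are unchanged. The first
shares with $[0,0,0]$ the link $\{(0,1,0),(0,1,1)\}$, of type 1. The
second shares with it the link $\{(0,1,0),(1,1,0)\}$, of type 3.
The two links of type 4 are the following.
$$\begin{array}{c|c|c|c}
\text{block}&\text{cubes }x_1,x_2,x_3&x_1,\dots,x_4&x_1',\dots,x_4'\\ \hline
{[1,0,-1]}&(1,0,0),\,(1,1,0),\,(2,1,0)&1,1,1,0&2,2,0,0\\
{[0,-2,0]}&(1,-1,0),\,(1,-2,0),\,(0,-2,0)&0,0,0,1&2,2,1,1
\end{array}$$
The first lies in $[0,0,0]$. The second joins $(1,-1,0)$ to an
unchanged cube, and the symmetry gives the link for $(2,0,1)$.

\medskip

\noindent
{\bf Example 4.}
Let $N$ be a large multiple of $12$. We modify the woodpile
periodically with respect to $N\Z^3$, at places which are at distance
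at least $20$ from each other. We put a pillar in every layer. We also
insert the two double pillars and the modification of Example~3, each
translated by a horizontal vector with even coordinates. Call the
resulting coloring $\varphi^*$.

Let $\cS$ consist of all colorings obtained from $\varphi^*$ by an
isometry of the tiling which preserves the parity of vertices,
followed by a permutation of the colors. Then $\cS$ has the properties
stated in Lemma~\ref{col}.

\medskip
{\em Verification.}
The set $\cS$ is finite, since its members are $N\Z^3$-periodic.
Property (a) was checked in Examples 1--3. By symmetry it is enough to
prove (b) for $\varphi^*$.

We show first that a link is openable if it has one of the six types
in one of its even blocks. By Examples 1--3, the coloring $\varphi^*$
contains links whose two even blocks realize each of the pairs
$$(1,*),\quad(3,*),\quad(4,*),\quad(2,3),\quad(5,4),\quad(6,4).$$
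Here a number is a type, and $*$ stands for a monochromatic block.
Let $\varphi\in\cS$, and let a link with even blocks $z,z'$ have type
$t$ in $z$. Take the pair $(t,t')$ from this list. There is an
isometry which carries the corresponding block and link of $\varphi^*$
to $z$ and the given link, and which matches the colors up to a
permutation. It extends to an isometry of the tiling, and this
extension preserves parity because it maps one even vertex to another.
So some member of $\cS$ agrees with $\varphi$ on $z$ and realizes $t'$
in $z'$. If $t'=*$, we are done. Otherwise $t'$ is 3 or 4, and we
repeat the argument once, with $z$ and $z'$ exchanged.

Call a monochromatic link of the woodpile {\em intact} if one of its
even blocks contains no recolored cube. Intact links have type 1, 2 or
3 in that block and so are openable. Enclose each modification in the
smallest box containing all blocks that meet its recolored cubes.
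These boxes are far apart, so the part of any net outside them is
connected by intact links. We claim that every unchanged cube inside a
box can be joined to this part by intact links, by following its rod
in a suitable direction.

The recolored cubes in the box lie in two consecutive layers $k$ and
$k+1$. For a link in a rod of layer $k$ or below, consider its even
block which reaches downwards. The only recolored cubes that this
block can contain are those of layer $k$. For the higher layers we use
the block which reaches upwards. So only rods in the layers $k$ and
$k+1$ can be affected, and the two layers are treated in the same way.

If layer $k$ contains a single recolored cube, then two of the
downward even blocks contain it. They affect the two links at this
cube in its own rod, and one link in each of the two neighboring rods.
The claim follows in this case, which covers all pillars and double
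pillars.

In Example~3 it suffices, by symmetry, to consider layer $0$. The
downward even blocks containing a recolored cube are
$$[-1,0,-1],\quad[0,-1,-1],\quad[1,0,-1],\quad[1,-2,-1].$$
In the rods $j=0$ and $j=-1$ they affect only links containing a
recolored cube. They affect one link in the rod $j=-2$, and two links
in the rod $j=1$. One of these two is $\{(-1,1,0),(0,1,0)\}$, which is
intact because its other even block $[-1,1,0]$ is unchanged. This
proves the claim. Thus the unchanged cubes of each net are connected
by openable links.

It remains to attach the recolored cubes and to join the nets. The two
even blocks of a vertical link of a pillar have only this link in
common. So even for a double pillar, one of them contains no other
recolored cube, and the link has type 5 or 6 there. Hence every pillar
is joined by openable links to the nets of its color above and below
it. As there is a pillar in every layer, all nets of one color are
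joined to each other.

In Example~3, four of the recolored cubes are joined to $(0,1,0)$ by
links inside the monochromatic block, and such links are openable by
definition. The other two are attached by links of type~4. This proves
(b), and with it Lemma~\ref{col}.~\hfill$\Box$

\end{document}
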